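\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\begin{document}
\title[Complex threefolds with prescribed $2$-type]
{Complex threefolds with trivial canonical bundle and prescribed homotopy $2$-type}
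\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the boundary of a regular neighborhood in $\RR^7$ of a finite
connected complex of dimension at most three. We show that
$M\#k(S^3\times S^3)$ has a complex structure with trivial canonical
bundle for all large $k$. This gives a stable solution of Calabi's problem
for $\Sigma_g\times S^4$ in every genus. It also shows that the homotopy
$2$-type of every finite complex is that of a compact complex threefold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our aim is to construct complex structures on six-manifolds with arbitrary
fundamental group, while keeping control of the diffeomorphism type.
The six-sphere is now known to carry many complex structures
\cite{AC,Engel,V1,LR,V2}. The question behind these examples is Yau's
\cite[Problem~52]{Yau}: is every closed almost complex manifold of
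dimension at least six complex? A classical test case, due to Calabi
\cite{Calabi}, is the hypersurface $\Sigma_g\times S^4$ of $\RR^7$.
It was settled for $g=0$ in \cite{GFL,LLZ} and for $g=1$ in \cite{GTY}.

We treat a large class of six-manifolds, including all of Calabi's, after
connected sum with copies of $S^3\times S^3$. This operation does not change
the \emph{$2$-type} $P(M)$, the second stage of the Postnikov tower of $M$.
Recall that $P(M)$ records the group $\pi_1$, the $\pi_1$-module $\pi_2$,
and the first $k$-invariant.

\begin{theorem}\label{main}
Let $M$ be a closed connected spin six-manifold satisfying one of the
following conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is the boundary of a regular neighborhood in $\RR^7$ of a finite
complex of dimension at most three.
\item $\pi_1(M)$ is free and $\pi_2(M)$ is a torsion-free abelian group.
\item The class of $M$ in $\Omega_6^{\Spin}(P(M))$ lies in the subgroup
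generated by the maps $\CC\PP^3\to P(M)$.
\end{enumerate}
Then, for every sufficiently large $k$, the manifold $M\#k(S^3\times S^3)$
admits a complex structure with holomorphically trivial canonical bundle.
\end{theorem}

Conditions (i) and (ii) will be shown to imply (iii). Two consequences
of (i) are the following.

\begin{corollary}\label{calabi}
The conclusion of Theorem~\ref{main} holds for $\Sigma_g\times S^4$ for
every $g$, for $Y\times S^3$ for every closed connected orientable
three-manifold $Y$, and for $\#_r(S^1\times S^5)$ for every $r$.
\end{corollary}

\begin{corollary}\label{types}
Every finite connected complex has the $2$-type of a compact complex
threefold with trivial canonical bundle. In particular, a group is the
fundamental group of a compact complex threefold with $\pi_2=0$ if and only
if it has a classifying space with finite three-skeleton.
\end{corollary}

We start from a twisted quotient $X$ of $SL_2(\CC)$, which is an
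$S^3$-bundle over a closed hyperbolic three-manifold $N$. Closed geodesics
of $N$ are covered by elliptic curves in $X$. We replace finitely many of
these curves by Hopf surfaces, obtaining a threefold $X'$. The twisting lets
us do this without changing the canonical bundle. A pair of pants in $N$
bounded by three of the geodesics then determines a rigid rational curve in
$X'$, through the hypergeometric equation. We contract such curves and
smooth the resulting nodes to obtain the final threefold $Z$. Each threefold
bounds a seven-manifold, whose cells are listed in \eqref{table}.
\begin{align}\label{table}
\begin{array}{c|c|c|c}
\text{threefold}&\text{object in }N&\text{operation}&\text{new cells}\\\hline
X&N&\text{twisted quotient}&N\\
X'&\text{closed geodesic}&\text{Hopf transformation}&e^2\text{ and a trivial }e^3\\
Z&\text{pair of pants}&\text{conifold transition}&e^3
\end{array}
\end{align}

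Section~\ref{pants} shows that arbitrary three-cells can be attached in this
way. Sections~\ref{hopf} and~\ref{curves} construct $X'$ and its rational
curves. Section~\ref{smooth} proves that the nodes can be smoothed, and
Section~\ref{top} identifies the resulting smooth manifold.

\subsection{Statement}
The twisted quotients are due to Ghys \cite{Ghys}, and our calculation of
their cohomology adapts that of Akhiezer \cite{Akh}. The replacement of an
elliptic curve by a Hopf surface is due to Tsuji \cite{Tsuji}. Viaclovsky
generalized it under the name \emph{Hopf transformation} in \cite{V2}.
Producing curves in quotients of $SL_2(\CC)$ from linear differential
equations is an idea of Ghys; see \cite{CDHL}. Smoothing nodes subject to a
homological relation goes back to Clemens and Friedman
\cite{Clemens,Friedman}. The smoothing theorem of Tian \cite{Tian} uses the
$\partial\bar\partial$-lemma, which is not available here, so we prove the
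version that we need.

We do not obtain a bound for $k$. A compact threefold with trivial canonical
bundle has $b_3>0$, so the summands cannot all be removed from
Theorem~\ref{main} when $M=\Sigma_g\times S^4$. Calabi's question for
$\Sigma_g\times S^4$ itself, with $g\geq2$, is not settled here.

\subsection{Other related work}
For $M=S^6$, Theorem~\ref{main} is due to Clemens and Friedman, and it holds
for $k\geq2$ by Lu--Tian \cite{LT}. Taubes \cite{Taubes} showed that every
finitely presented group is the fundamental group of a compact complex
threefold; see also \cite{PP}. His examples are twistor spaces, which have
$\pi_2\neq0$. Corollary~\ref{types} extends his realization theorem from
$\pi_1$ to the whole $2$-type. Fine--Panov \cite{FP} obtained threefolds with
trivial canonical bundle by resolving quotients of $SL_2(\CC)$. For open
manifolds, the existence problem is solved in \cite{QT}.

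\section{The hyperbolic manifold and the pants}\label{pants}

\subsection{Systems of pants}
Fix a finite connected complex $K$, and set
\begin{align*}
 \pi=\pi_1(K),\qquad F_2=\langle f_1,f_2,f_3\mid f_1f_2f_3\rangle,\qquad
 F=F_2*\langle f_0\rangle,\qquad G=SL_2(\CC).
\end{align*}
There are closed oriented hyperbolic three-manifolds whose fundamental
groups map onto free groups of any given rank \cite{Lub}. Choose such a
manifold $N$, with group $\Gamma$, and a surjection $\Gamma\to\pi\times F$
which factors through a free group. The first component is then induced by a
map $N\to K$. We make this map an inclusion by passing to its mapping
cylinder. We also lift $\Gamma$ to a torsion-free lattice in $G$
\cite{Culler}.

Let $\theta:\Gamma\to F_2$ be the map obtained by killing $f_0$. Put
$R=\ker(\Gamma\to\pi)$ and $\Gamma_0=\ker\theta$. The group $R$ maps onto
$F$. Functions on $F_2$ or $F$ will also be regarded as functions on
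$\Gamma$.

We call the indices $j\in\{1,2,3\}$ \emph{colors} and read them modulo three.
Let $\chi_j:F\to\{\pm1\}$ be the character equal to $1$ on $f_0,f_j$ and to
$-1$ on $f_{j+1},f_{j+2}$. A \emph{$\chi_j$-cocycle} is a function with
$u(\gamma\delta)=u(\gamma)+\chi_j(\gamma)u(\delta)$. Let $n_j:F\to\ZZ$ be the
$\chi_j$-cocycle which vanishes on $F_2$ and has $n_j(f_0)=1$. The map
$n=(n_1,n_2,n_3)$ is a homomorphism on $\Gamma_0$. Its values on the
conjugates of $f_0$ show that $n(\Gamma_0)$ has rank three. We have
\begin{align}\label{conj}
 n_j(\gamma a\gamma^{-1})=n_j(a)+(1-\chi_j(a))\,n_j(\gamma)
 \qquad(\gamma\in\Gamma_0).
\end{align}

An element $a\in R$ has \emph{color} $j$ if $\theta(a)=f_j$. Its \emph{pitch}
is then $n_j(a)$. A \emph{system} consists of a finite set of colored
elements, called \emph{cuffs}, and a finite set of \emph{pants}. A pants is a
triple $(a_1,a_2,a_3)$ with $a_1a_2a_3=1$, in which $a_j$ is a
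$\Gamma_0$-conjugate of a cuff of color $j$. We require the following.
\begin{enumerate}[label=(S\arabic*)]
\item Different cuffs of the same color have different pitches.
\item Different pants have at most one cuff in common.
\item A $\chi_j$-cocycle $\Gamma\to\CC$ which vanishes on all cuffs of color
$j$ is a coboundary.
\item There are three cuffs of different colors, no two of which belong to a
common pants.
\end{enumerate}

Since $f_j$ is not a proper power, a cuff generates the stabilizer of its
axis in hyperbolic space. Different cuffs determine different closed
geodesics. Indeed, if $\gamma a\gamma^{-1}=a'^{\pm1}$, then applying $\theta$
shows that the sign is positive, that $a,a'$ have the same color $j$, and that
$\theta(\gamma)\in\langle f_j\rangle$. Hence the pitches agree.

Let $B$ be obtained from $N$ by attaching a two-cell along each cuff.
As $N$ is aspherical, a pants $P$ determines a map of a three-holed sphere to
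$N$. Capping it with the three two-cells gives a class $[P]\in\pi_2(B)$.

\begin{lemma}\label{start}
There is a system with no pants for which $N\to K$ extends to a map $B\to K$
that is bijective on $\pi_1$ and surjective on $\pi_2$.
\end{lemma}

\begin{proof}
The group $\cC=\pi_2(K,N)$ is generated by finitely many $\Gamma$-orbits, and
its boundary map $\partial$ has image $R$. Let
$\cC_j=(\theta\partial)^{-1}(f_j)$. The three sets $\cC_j$ generate $\cC$.

Suppose that a $\chi_j$-cocycle $u$ vanishes on $\partial\cC_j$. It then
vanishes on $R\cap\Gamma_0$ and descends to $\pi\times F_2$. It vanishes on
$\pi$ because $\pi$ commutes with $f_{j+1}$. Since $u(f_j)=0$, it is a
coboundary. The space of cocycles is finite-dimensional. We can therefore
choose finitely many elements $c$ of the $\cC_j$, including one of each color,
whose orbits generate $\cC$ and whose boundaries satisfy (S3).

Take $t\in\cC$ whose boundary maps to $f_0$. Replace each $c$ by $ct^m$ and
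$ct^{m+1}$, where $m$ depends on $c$. Both properties are retained, and
suitable exponents give (S1). Use the boundaries of these elements as cuffs,
and the elements themselves to define $B\to K$. Then $\pi_2(B,N)\to\cC$ is
onto, which proves the lemma.
\end{proof}

\subsection{Representing a spherical class}
Fix a system, and let $\cF=\pi_2(B,N)$. This group is generated by the
$\Gamma$-translates of the two-cells, and conjugation by $h\in\cF$ is the
action of $\partial h\in\Gamma$. A \emph{letter} of color $j$ is a
$\Gamma_0$-translate of the cell of a cuff of color $j$. Consider a triangle
with vertices $0,1,2$, whose edge of color $j$ runs from $j-1$ to $j$.
A \emph{closed word} is a closed edge path at $0$, with each step labelled by
a letter of the corresponding color. Its value is the product of the labels,
inverted on backward steps.

\begin{lemma}\label{words}
Every element of $\cF_0=\ker(\theta\partial)$, and hence every element of
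$\pi_2(B)=\ker\partial$, is the value of a closed word.
\end{lemma}

\begin{proof}
The values form a $\Gamma_0$-invariant subgroup $\cH\subset\cF_0$. Choose
letters $b_1,b_3$ of colors $1,3$. For $h\in\cF_0$, the elements
$(hb_1h^{-1})b_1^{-1}$ and $b_3^{-1}(hb_3h^{-1})$ lie in $\cH$. It follows that
$b_1$ and $b_3$ normalize $\cH$. Since $\Gamma$ is generated by
$\Gamma_0,\partial b_1,\partial b_3$, the subgroup $\cH$ is $\Gamma$-invariant
and normal. In $\cF/\cH$, every letter of color $1,2,3$ equals
$b_1,\ b_1^{-1}b_3^{-1},\ b_3$, respectively. Thus the subgroup generated by
$b_1,b_3$ is $\Gamma$-invariant and is all of $\cF/\cH$. These generators map
to a basis of $F_2$, so $\cH=\cF_0$.
\end{proof}

There is a simple way to enlarge a system. Let $r_1^0,r_2^0,r_3^0$ be the
cuffs in (S4). For $l\geq1$, choose $\gamma_{l,j}\in\Gamma_0$ and define a cuff
$r_j^l$ of \emph{generation} $l$, together with a pants, by
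\begin{align}\label{gen}
 r_j^l\cdot\gamma_{l,j}\,r_{j+1}^{l-1}\,\gamma_{l,j}^{-1}\cdot r_{j+2}^{l-1}=1.
\end{align}
By \eqref{conj}, the pitch of $r_j^l$ is $-2n_j(\gamma_{l,j})$ plus a term
determined by earlier generations. We can therefore add these cuffs and pants
one at a time, indefinitely, preserving (S1)--(S3). The last completed
generation supplies (S4) until the next one is begun.

\begin{proposition}\label{gadget}
Let $\kappa\in\pi_2(B)$. There is a larger system, with $d$ new cuffs and new
pants $P_0,\dots,P_d$, which has the following properties. If $B'$ is its
complex, then
\begin{align*}
 B'\cup_{[P_1]}e^3\cup\dots\cup_{[P_d]}e^3
\end{align*}
collapses onto $B$, and in this space $[P_0]$ is freely homotopic to $\kappa$.
\end{proposition}

\begin{proof}
Write $\kappa$ as the value of a closed word of length at least three. This
labels the boundary of a disc $\Delta$, and colors its vertices. We first
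extend the coloring to a triangulation of $\Delta$, with adjacent vertices
colored differently, so that
\begin{enumerate}[label=(\alph*)]
\item every triangle and every interior edge has an interior vertex;
\item no interior vertex is adjacent to two boundary vertices of the same color.
\end{enumerate}
Put a triangle with a new apex on each boundary edge. At each boundary vertex,
fill the gap between the two adjacent triangles by a fan of two or three
triangles, as the colors require. This collar ensures (a) and (b). To fill the
remaining polygon, repeatedly cut off three consecutive vertices of different
colors. If only two colors remain, cone to a vertex of the third color.
Orient and color all edges as in the standard triangle.

Choose a forest of interior edges which joins each interior vertex to
$\partial\Delta$ by a unique path. If it has $m$ edges, construct generations
$1,\dots,2m+1$ by \eqref{gen}. Label the $l$-th edge of the forest by a
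$\Gamma_0$-conjugate of the cuff of generation $2l$ having its color. Label
boundary edges by the boundaries of their letters. Since $\partial\kappa=1$,
there are elements $g_v\in R$, equal to $1$ at the base vertex, such that each
labelled edge $v\to w$ has label $g_v^{-1}g_w$. For every remaining edge,
declare $g_v^{-1}g_w$ to be a new cuff. It has the color of the edge. Declare
each triangle to be a pants.

We check (S1). All pitches are affine functions of the vectors $n(\gamma)$ of
the chosen conjugating elements. Allow these vectors to vary rationally. The
pitches of the $r_j^l$, $l\geq1$, can then be prescribed arbitrarily. By
\eqref{conj}, so can the other two coordinates of $n$ on each forest label.
Hence the coordinates of the vectors $n(g_v)$ at interior vertices, together
with the pitches of the unused $r_j^l$, are independent affine functions. The
pitch of an edge $v\to w$ of color $j$ is $\pm(n_j(g_w)-n_j(g_v))$, with sign
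depending only on $j$. By (a) and (b), the interior edges of color $j$ give
distinct nonconstant functions. Thus (S1) fails only on finitely many proper
affine subspaces. They can be avoided because $n(\Gamma_0)$ has rank three.

Different interior edges carry different cuffs. A triangle has at most one
boundary edge, and by (b), two triangles with boundary edges are never
adjacent. So two triangles have at most one cuff in common. No two cuffs of a
triangle belong to an old pants or to a pants \eqref{gen}, by our use of one
cuff from each of the generations $2,4,\dots,2m$. This proves (S2). Condition
(S3) is inherited, and generation $2m+1$ gives (S4).

The interior edges outside the forest form a spanning tree of the dual graph.
Take as $P_0$ a triangle whose orientation agrees with that of
$\partial\Delta$. Proceeding along the dual tree from $P_0$, we can collapse
the three-cell of every other triangle through the two-cell of a new cuff.
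Then we collapse the cells coming from \eqref{gen} in reverse order. Since all
the other triangles have been filled, $[P_0]$ is freely homotopic to the value
of the boundary word.
\end{proof}

\section{The twisted quotient and the Hopf transformations}\label{hopf}

Fix a system. For a representation $\sigma:F\to SU(2)$, let
\begin{align}\label{twist}
 X_\sigma=\Gamma\backslash G,\qquad\gamma\cdot g=\gamma g\sigma(\gamma)^{-1}.
\end{align}
This is a compact complex threefold and a linear $S^3$-bundle over
$N=\Gamma\backslash G/SU(2)$. The bi-invariant holomorphic volume form $\Omega$
descends to it. In the left-invariant frame, its tangent bundle is the flat
bundle $\fg_\sigma$ defined by $\Ad\sigma$.

Choose anticommuting quaternion units $e_1,e_2,e_3\in SU(2)$ with
$e_1e_2e_3=1$. They form a basis of $\fg=\mathfrak{sl}_2(\CC)$. Define
\begin{align*}
 \sigma_0(f_j)=e_j,\qquad\sigma_0(f_0)=1,\qquad\text{so that}\qquad
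 \Ad\sigma_0(\gamma)\,e_j=\chi_j(\gamma)e_j.
\end{align*}
We always take $\sigma$ near $\sigma_0$.

Let $a$ be a cuff of color $j$. In calculations at this cuff, we use a unitary
basis with $e_j=\diag(i,-i)$, and put $D(s)=\exp(2\pi se_j)$. Write
\begin{align*}
 a=pD(\alpha)p^{-1},\qquad\sigma(a)=wD(\beta)w^{-1}.
\end{align*}
Here $\alpha\notin\RR$, since $a$ is loxodromic. The pair $(w,\beta)$ depends
holomorphically on $\sigma\in\operatorname{Hom}(F,G)=G^3$, equals $(1,1/4)$ at
$\sigma_0$, and lies in $SU(2)\times\RR$ when $\sigma$ is unitary. Set
$c(a)=\alpha-1/4$. By adding integers to the exponents $\alpha$, we arrange that
\begin{align}\label{ratio}
 \text{the ratios }c(a)/c(a')\text{, for ordered pairs of cuffs }a\neq a'
 \text{, are all different.}
\end{align}
In particular, the numbers $c(a)$ are distinct.

Put $\tau=\alpha-\beta$ and $\nu=2\beta\in(1/3,2/3)$. In the chart
\begin{align}\label{chart}
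 g=pD(s)\begin{pmatrix}1&x\\y&1+xy\end{pmatrix}w^{-1},\qquad
 (s,x,y)\in\CC/\ZZ\times\CC^2,
\end{align}
the form $\Omega$ is a constant multiple of $ds\wedge dx\wedge dy$, and $a$ acts by
\begin{align*}
 (s,x,y)\longmapsto(s+\tau,\,e^{2\pi i\nu}x,\,e^{-2\pi i\nu}y).
\end{align*}
Let $U_a$ be the quotient of $\{|x|,|y|<\delta\}$ by this action. It contains
the elliptic curve $E_a=\{x=y=0\}=\CC/(\ZZ+\tau\ZZ)$.

Write $t^r=e^{2\pi irs/\tau}$ and $q^r=e^{2\pi ir/\tau}$, and note that
$|q|\neq1$. Define $x',y'$ by $x=t^\nu x'$ and $y=t^{1-\nu}y'$. The functions
$t,x',y'$ are invariant under $a$, while $s\mapsto s+1$ acts by
\begin{align}\label{deck}
 (t,x',y')\longmapsto(qt,\,q^{-\nu}x',\,q^{\nu-1}y').
\end{align}
Consider the Stein Reinhardt domain
$V=\{|t|^\nu|x'|<\delta,\ |t|^{1-\nu}|y'|<\delta\}\subset\CC^3$. Then $U_a$ is
the first of the two quotients
\begin{align*}
 U_a=(V\setminus\{t=0\})/\ZZ,\qquad U_a'=(V\setminus\{x'=y'=0\})/\ZZ
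\end{align*}
by \eqref{deck}. The second contains the Hopf surface $H_a=\{t=0\}$, and
$U_a'\setminus H_a=U_a\setminus E_a$.

Suppose that the $E_a$ embed disjointly in $X_\sigma$. The same is then true of
the $U_a$ for small $\delta$. Let $X'_\sigma$ be obtained by replacing each
$U_a$ by $U'_a$.

\begin{lemma}\label{round}
The threefold $X'_\sigma$ is compact, and $\Omega$ extends to a nowhere-zero
holomorphic form on it. Smoothly, each replacement is the effect of attaching
$S^1\times D^2\times D^4$ along a tube $S^1\times\partial D^2\times D^4$ around
$E_a$. The circles $S^1$ and $\partial D^2$ are the periods $1$ and $\tau$ of
$E_a$, and $D^2$ is a normal disc of $H_a$.
\end{lemma}

\begin{proof}
We have $ds\wedge dx\wedge dy=\frac{\tau}{2\pi i}\,dt\wedge dx'\wedge dy'$,
because the two weights add up to one. Write
$(x',y')=(r^\nu\omega_1,r^{1-\nu}\omega_2)$ with $r>0$ and $\omega\in S^3$.
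In the coordinates $(-\log r,rt,\omega)$, the set $\{r|t|\leq\epsilon\}\subset U'_a$
is the mapping torus of a rotation of $D^2\times S^3$. In the coordinates
$(\log|t|,\,t/|t|,\,|t|^\nu x',\,|t|^{1-\nu}y')$, the corresponding subset of
$U_a$ is the mapping torus of the same rotation of $S^1\times D^4$. Together
they bound its mapping torus on $D^2\times D^4$, which is a product.
\end{proof}

\section{The rational curves}\label{curves}

\subsection{The hypergeometric equation}
Let $\cP=\PP^1\setminus\{p_1,p_2,p_3\}$. Identify the deck group of its
universal cover $\widetilde\cP$ with $F_2$, where $f_j$ is a positive loop around
$p_j$. Let $L_j$ be a holomorphic function on $\widetilde\cP$ such that
$\cos2\pi L_j$ is the M\"obius function taking $p_j,p_{j+1},p_{j+2}$ to
$\infty,1,-1$. After choosing the sign of $L_j$, we have
\begin{align}\label{Lj}
 L_j(fz)=\chi_j(f)L_j(z)+m_j(f),\qquad m_j(f_j)=1,
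\end{align}
with $m_j$ an integral $\chi_j$-cocycle on $F_2$. We use the following
elementary properties.
\begin{enumerate}[label=(L\arabic*)]
\item $L_j$ has no critical point and takes no value in $\frac12\ZZ$.
\item At any point, at most one of $L_1,L_2,L_3$ is real. Indeed, the three
punctures divide the circle through them into three arcs, and $L_j$ is real
exactly over the arc opposite to $p_j$.
\item On the horodisc preserved by $f_j$, the function $\zeta=e^{2\pi iL_j}$ is a
local coordinate at $p_j$. For $l\neq j$, the function $L_l$ is a constant plus
$\zeta^{1/2}$ times a holomorphic unit.
\end{enumerate}

For $c\in\CC^3$, let $Y_c:\widetilde\cP\to G$ be the solution of
\begin{align}\label{ode}
 Y_c^{-1}dY_c=2\pi\sum_jc_je_j\,dL_j
\end{align}
which equals $1$ at a fixed base point. By \eqref{Lj}, there is a representation
$\rho_c:F_2\to G$ with $Y_c(fz)=\rho_c(f)Y_c(z)\sigma_0(f)^{-1}$, and
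$\rho_0=\sigma_0$.

Near $p_j$, put $\alpha=c_j+1/4$ and $\widetilde Y=Y_cD(L_j/4)$. Conjugation by
$D(-L_j/4)$ multiplies the upper and lower off-diagonal entries by $\zeta^{-1/2}$
and $\zeta^{1/2}$. By (L3), the form $\widetilde Y^{-1}d\widetilde Y$ therefore has
a simple pole, with upper triangular residue and diagonal entries
$\alpha,-\alpha$. If $2\alpha\notin\ZZ$, the Frobenius method gives
\begin{align}\label{frob}
 Y_cD(L_j/4)=\mathrm{const}\cdot D(\alpha L_j)\,h_c(\zeta),
\end{align}
where $h_c$ is holomorphic in $(c,\zeta)$, takes values in $G$, and is upper
triangular at $\zeta=0$. In particular, $\rho_c(f_j)$ has trace $2\cos2\pi\alpha$.

Now let $P=(a_1,a_2,a_3)$ be a pants. Let $c_j$ and $b_j$ be the numbers
$\alpha-1/4$ and $\beta-1/4$ of its cuff of color $j$. The $a_j$ generate a
discrete free group of rank two, which is irreducible. The $\sigma(a_j)$ also
generate an irreducible group. By Fricke's theorem, an irreducible
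representation $F_2\to G$ is determined up to conjugacy by the traces of
$f_1,f_2,f_3$. Hence
\begin{align*}
 a_j=A\rho_c(f_j)A^{-1},\qquad\sigma(a_j)=A_\sigma\rho_b(f_j)A_\sigma^{-1},
\end{align*}
with $A_\sigma$ holomorphic in $\sigma$ and $A_{\sigma_0}=1$. The map
\begin{align}\label{gP}
 g_P=AY_cY_b^{-1}A_\sigma^{-1}
\end{align}
satisfies $g_P(f_jz)=a_j\cdot g_P(z)$ for the action \eqref{twist}. Thus $\pm g_P$
descend to two maps $\cP\to X_\sigma$. At $\sigma_0$ we have $g_P=AY_c$, which is
an immersion.

\begin{lemma}\label{ends}
Each end of $\pm g_P$ at a cuff $a$ extends to a holomorphic disc in $U'_a$,
transverse to $H_a$. There is $\epsilon>0$ such that, for all unitary $\sigma$
near $\sigma_0$, the discs $|\zeta|\leq\epsilon$ of all the ends at $a$ are
embedded and pairwise disjoint in $U'_a$.
\end{lemma}

\begin{proof}
After translating by an element of $\Gamma_0$, we may assume $a_j=a$. By
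\eqref{frob},
\begin{align*}
 g_P=pD(\alpha L_j)\,h(\zeta)\,D(-\beta L_j)\,w^{-1},\qquad h_{21}(0)=0,
\end{align*}
with $h$ holomorphic in $(\sigma,\zeta)$. Comparison with \eqref{chart} gives
\begin{align}\label{endf}
 t=\zeta h_{11}^{1/\tau},\qquad x'=h_{12}\,h_{11}^{-1-\nu/\tau},\qquad
 y'=\zeta^{-1}h_{21}\,h_{11}^{1-(1-\nu)/\tau}.
\end{align}
These functions are holomorphic at $\zeta=0$, and $t$ is a coordinate. By
continuity, it suffices to prove at $\sigma_0$ that $(x',y')(0)\neq0$ and that
different ends give different points of $H_a$.

At $\sigma_0$ we have $\nu=1/2$, so $x\sim x_0\zeta^{1/2}$ and
$y\sim y_0\zeta^{1/2}$, where $(x_0,y_0)$ is a nonzero multiple of $(x',y')(0)$.
The leading off-diagonal entries of $g_P^{-1}dg_P$ are
\begin{align*}
 (1+4c_j)x_0\,d\zeta^{1/2},\qquad(1-4c_j)y_0\,d\zeta^{1/2}.
\end{align*}
The matrices $e_{j+1},e_{j+2}$ span the off-diagonal matrices. By \eqref{ode} and
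(L3), the pair $(x_0,y_0)$ is therefore the image of $(c_{j+1},c_{j+2})$ under a
linear isomorphism depending only on $a$. In particular, it is nonzero.
The ratio $[x':y']$ is well defined on $H_a$ when $\nu=1/2$. It separates the ends
of different pants, by (S2) and \eqref{ratio}. Finally, $-1=D(1/2)$ acts on $H_a$
as multiplication by $q^{-1/4}$, which has no fixed point. This separates $g_P$
from $-g_P$.
\end{proof}

\subsection{General position}
Let $\cA$ be the disjoint union of the curves $E_a$ and of two copies of $\cP$ for
each pants.

\begin{proposition}\label{embed}
For almost every unitary $\sigma$ near $\sigma_0$, the map $\cA\to X_\sigma$ is an
injective immersion.
\end{proposition}

\begin{proof}
The map is an immersion by continuity and Lemma~\ref{ends}. A double point lifts
to an equation $g_1(\sigma,z_1)=g_2(\sigma,z_2)$ in $G$. Each \emph{sheet} $g_1,g_2$
is a $\Gamma$-translate of some $\pm g_P$ or of a torus $s\mapsto pD(s)w^{-1}$, and
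is holomorphic in $\sigma\in G^3$. Call the double point \emph{regular} if
$g_2^{-1}g_1$ is a submersion there, as a function of $(\sigma,z_1,z_2)$.

\smallskip\noindent\emph{Step 1: at $\sigma_0$, every double point is regular.}
A tangent vector to $G^3$ at $\sigma_0$ has the form
$\dot\sigma\sigma_0^{-1}=2\pi\sum u_je_j$, where the $u_j$ are arbitrary
$\chi_j$-cocycles on $F$. Write the variation of a sheet as
$g^{-1}\dot g=-2\pi\sum\xi_je_j$.

For $g_P$, differentiating \eqref{gP} shows that $d\xi_j$ is a constant multiple
of $dL_j$, and equivariance gives
$\xi_j(f_lz)=\chi_j(f_l)\xi_j(z)+u_j(a_l)$. These conditions determine $\xi_j$ from
$u_j$. Translation by $\gamma\in\Gamma_0$ adds $u_j(\gamma)$ to $\xi_j$. Other
translates need not be considered, since $\theta$ maps the group of a pants onto
$F_2$. Thus, on a pants sheet,
\begin{align}\label{var}
 \xi_j=L_j\quad\text{if }u_j=m_j,\qquad
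 \xi_j\in n_j(a_j)L_j+\RR\quad\text{if }u_j=n_j.
\end{align}
Its tangent vector is given by \eqref{ode} and has three nonzero components.

Now consider the torus sheet belonging to a conjugate $a'$ of a cuff of color $l$.
It is a left coset of $\exp(\CC e_l)$, with tangent $e_l$. On this sheet,
$g^{-1}a'g$ commutes with $\sigma(a')$ for all $\sigma$. Differentiating gives
\begin{align}\label{vart}
 \xi_j=\tfrac12u_j(a')\qquad(j\neq l).
\end{align}

Let $I\subset\fg$ be the image of the differential of $g_2^{-1}g_1$. It contains
both tangent vectors. It contains $e_j$ whenever the two values of $\xi_j$ differ
for some $u_j$. We show that $I=\fg$.

Two torus sheets of the same color which meet are equal. They then lie over the
same axis, and do not give a double point. Suppose that they belong to $a',a''$ of
different colors, and let $j$ be the third color. Modulo two, $m_j$ is a
homomorphism, so $m_j(a')+m_j(a'')\equiv m_j(f_j)=1$. By \eqref{vart}, $e_j\in I$,
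and $I=\fg$.

For a pants sheet and a torus sheet of color $l$, (L1) and
\eqref{var}--\eqref{vart} give $e_j\in I$ for both $j\neq l$. Again $I=\fg$.

For two pants sheets, it suffices to find two of the $e_j$ in $I$. By \eqref{var},
we may assume that $L_j(z_1)=L_j(z_2)$ for two values of $j$. Then $z_2=fz_1$ for
some $f\in F_2$. By (L1), $\chi_j(f)=1$ for these two values, and hence for all
three. Thus $\sigma_0(f)=\pm1$, and each $L_j\circ f-L_j$ is an integer.

Suppose that the sheets are $\pm\gamma_1g_P$ and $\pm\gamma_2g_P$ for the same $P$,
with $\gamma_1,\gamma_2\in\Gamma_0$. Equivariance gives
$\gamma_1=\pm\gamma_2A\rho_c(f)A^{-1}$. Since $-1\notin\Gamma$, applying $\theta$
gives $f=1$. The two sheets and the two points coincide, so this is not a double
point.

Suppose finally that the pants are different. If their cuffs of color $j$ differ
and $L_j(z_1)\notin\RR$, then $e_j\in I$ by (S1) and \eqref{var}. When there is no
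common cuff, (L2) finishes the proof. Otherwise, by (S2), there is exactly one, say
of color $3$. By (L2), $I$ contains $e_1$ or $e_2$, say $e_2$. The difference of the
two tangent vectors has zero $e_3$-component. Its $e_1$-component is nonzero,
because the numbers $c(a)$ are distinct. Hence $e_1\in I$.

\smallskip\noindent\emph{Step 2: for unitary $\sigma$ near $\sigma_0$, every double
point is regular.}
We first examine the ends. Use $s$ as the coordinate on an end at $a$, and
translate a given point by a power of $a$ so that $\operatorname{Im}s$ is bounded.
Then $|s|=O(|\log|t||)$. By \eqref{endf}, the functions $x,y$ and their first
derivatives in $(\sigma,s)$ are $O(|t|^{1/3}|\log|t||)$. Consequently, as $t\to0$,
the one-jet of the end in $(\sigma,s)$ approaches that of the torus sheet over $E_a$.

Suppose that there are nonregular double points for a sequence
$\sigma\to\sigma_0$. Lift them to a compact subset of $G$. With the above
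normalization, only finitely many translating elements occur. After passing to a
subsequence, the one-jet of each branch converges to the one-jet of a sheet at
$\sigma_0$. If the two limits lie over different points of $\cA$, this contradicts
Step~1. They cannot lie over the same point of a copy of $\cP$, since the map is an
embedding on a fixed neighborhood of that point. If they lie over the same point of
some $E_a$, then the double points already occur in the model $U_a$, among $E_a$ and
the ends at $a$. This contradicts Lemma~\ref{ends}.

\smallskip\noindent\emph{Step 3.}
The regular double points form countably many complex manifolds of dimension
$9+2-3=8$. Their images in $G^3$ are contained in countably many locally closed
complex submanifolds of positive codimension. Each of these meets the real form
$SU(2)^3$ in a set of measure zero.
\end{proof}

For $\sigma$ as in Proposition~\ref{embed}, the threefold $X'_\sigma$ is defined. By
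Lemma~\ref{ends}, the maps $\pm g_P$ extend to pairwise disjoint smooth rational
curves $C_P^\pm\subset X'_\sigma$.

\begin{lemma}\label{normal}
For $\sigma$ near $\sigma_0$, each $C_P^\pm$ has normal bundle
$\cO(-1)\oplus\cO(-1)$.
\end{lemma}

\begin{proof}
Glue the pullback of $TX_\sigma$ over $\cP$ to the pullbacks of
$TU'_a(-\log H_a)$ over the three discs. This gives a family of vector bundles
$\cE_\sigma$ on $\PP^1$, which is defined also at $\sigma_0$. At $p_j$, it has the frame
$t\partial_t,\ t^\nu\partial_x,\ t^{1-\nu}\partial_y$. At $\sigma_0$, the functions
$x,y$ are divisible by $\zeta^{1/2}$. By \eqref{chart}, this frame therefore spans
the same module as $e_j,\ \zeta^{1/2}e_{j+1},\ \zeta^{1/2}e_{j+2}$. Thus
$\cE_{\sigma_0}$ is a sum of three line bundles. The $j$-th has the meromorphic
section $\sin(2\pi L_j)e_j$, with no zero and one simple pole at $p_j$. Hence
$\cE_{\sigma_0}\simeq\cO(-1)^3$, and the same holds for nearby $\sigma$. The normal
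bundle is the quotient of $\cE_\sigma$ by $T\PP^1(-p_1-p_2-p_3)=\cO(-1)$.
\end{proof}

\section{The cohomology and the smoothing}\label{smooth}

\subsection{The choice of the twist}
Let $V_k$ be the $k$-th symmetric power of the standard representation of $G$. We
write $V_k$ when $\Gamma$ acts by its inclusion in $G$, and $V_{k,\sigma}$ when it acts
through $\sigma$. Raghunathan's theorem \cite{Rag} states that
$H^1(\Gamma',V_k)=0$ for every $k\geq1$ and every cocompact lattice
$\Gamma'\subset G$. Since $\sigma_0$ has finite image, we obtain
\begin{align}\label{vanish}
 H^1(\Gamma,V_k\otimes V_{k,\sigma})=
 H^1(\Gamma,V_k\otimes V_{k,\sigma}\otimes\fg_\sigma)=0\qquad(k\geq1)
\end{align}
at $\sigma=\sigma_0$. For each $k$, this is a Zariski open condition on $G^3$. Hence
\eqref{vanish} holds for almost every unitary $\sigma$.

Consider next the cocycles $u:\Gamma\to\fg_\sigma$ such that, for every cuff $a$, the
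vector $u(a)$ is orthogonal to the axis of $\Ad\sigma(a)$ for the Killing form. They
include the three-dimensional space of coboundaries. At $\sigma_0$ there are no
others, by (S3). By semicontinuity, there are no others for nearby $\sigma$.

We now fix $\sigma$ with this property which also satisfies \eqref{vanish},
Proposition~\ref{embed}, and Lemma~\ref{normal}. Write $X=X_\sigma$, $X'=X'_\sigma$,
and $X^\circ=X\setminus\bigcup E_a=X'\setminus\bigcup H_a$.

\begin{lemma}\label{cohX}
The natural maps $H^1(\Gamma,\CC)\to H^1(X,\cO)$ and
$H^1(\Gamma,\fg_\sigma^*)\to H^1(X,\Omega^1)$ are surjective. A class in
$H^1(X,\Omega^1)$ with zero image in every $H^1(E_a,\Omega^1_{E_a})$ is zero.
\end{lemma}

\begin{proof}
Since $G$ is Stein, the two sheaf cohomology groups are
$H^1(\Gamma,\cO(G)\otimes Q)$, with $Q=\CC$ or $\fg_\sigma^*$. They are
finite-dimensional. By the open mapping theorem, the coboundaries are therefore
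closed in the Fr\'echet space of cocycles. Convolution with the characters of $SU(2)$
gives $\Gamma$-equivariant projections of $\cO(G)$ onto the summands
$V_k\otimes V_{k,\sigma}$. Suitable finite combinations of these projections converge
pointwise to the identity. By \eqref{vanish}, a cocycle with zero component for $k=0$
is a limit of coboundaries, hence a coboundary. This proves surjectivity.

The restriction of the class of $u:\Gamma\to\fg_\sigma^*$ to $E_a$ is given by the
homomorphism of the period lattice with $1\mapsto0$ and
$\tau\mapsto\langle u(a),\partial_s\rangle\,ds$. It vanishes only if $u(a)$ annihilates
the axis of $\Ad\sigma(a)$. The last assertion follows from our choice of $\sigma$.
\end{proof}

\begin{lemma}\label{local}
Let $\cG$ be $\cO$ or $\Omega^1$, and let $\xi\in H^1(X',\cG)$. Then $\xi|_{X^\circ}$
extends to $X$. For $\cG=\Omega^1$, the extension can be chosen to have zero image in
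each $H^1(E_a,\Omega^1_{E_a})$. If $\xi|_{X^\circ}=0$, then $\xi=0$ for $\cG=\cO$, and
$\xi$ is a linear combination of the classes $c_1(\cO(H_a))$ for $\cG=\Omega^1$.
\end{lemma}

\begin{proof}
Cover $V'=V\setminus\{x'=y'=0\}$ by the Stein sets $\{x'\neq0\}$ and $\{y'\neq0\}$.
Classes in $H^1(V',\cO)$ are uniquely represented by Laurent series in the monomials
$t^lx'^{-m}y'^{-n}$, with $l\geq0$ and $m,n\geq1$. The map \eqref{deck} multiplies such
a monomial by $q^{l+\nu m+(1-\nu)n}$. The factors $dt,dx',dy'$ change the exponent by
$1,-\nu,\nu-1$. In every case the exponent is positive, so $H^1(V',\cG)$ has no
nonzero invariant class.

It follows that $H^1(U'_a,\cG)=H^1(\ZZ,\cG(V'))$, and $\cG(V')=\cG(V)$ by Hartogs'
theorem. Thus $\xi|_{U'_a}$ is represented by a section over all of $V$. The same
section defines a class on $U_a$ which agrees with $\xi$ off $E_a$. The
Mayer--Vietoris sequence gives a class on $X$ which restricts to these classes and to
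$\xi|_{X^\circ}$. For $\cG=\Omega^1$, its image in $H^1(E_a,\Omega^1_{E_a})$ is given
by the residue at $t=0$ of a holomorphic one-form on the $t$-axis. This is zero.

If $\xi|_{X^\circ}=0$, then $\xi$ comes from the groups $H^1_{H_a}(U'_a,\cG)$. These
consist of the invariant principal parts along $t=0$. By Hartogs' theorem, only the
monomials $t^{-l}x'^my'^n$ with $l\geq1$ and $m,n\geq0$ occur. Their exponent is
$-l-\nu m-(1-\nu)n$. For $\cG=\cO$ none is invariant. For $\cG=\Omega^1$ the only
invariant term is $dt/t$, whose image is a multiple of $c_1(\cO(H_a))$.
\end{proof}

Write $F^2A^k$ for the smooth $k$-forms whose components have type $(p,k-p)$ with
$p\geq2$. The next statement replaces the $\partial\bar\partial$-lemma.

\begin{proposition}\label{strict}
Every exact form in $F^2A^4(X')$ lies in $dF^2A^3(X')$.
\end{proposition}

\begin{proof}
Let $\psi=\psi^{2,2}+\psi^{3,1}$ be exact. By Lemmas~\ref{cohX} and~\ref{local}, the
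group $H^1(X',\Omega^1)$ is spanned by classes of $d$-closed $(1,1)$-forms. These pair
to zero with the $\bar\partial$-closed form $\psi^{2,2}$. By Serre duality,
$\psi^{2,2}=\bar\partial\eta^{2,1}$. After subtracting $d\eta^{2,1}$, we may assume
that $\psi$ has type $(3,1)$.

Identify $\Omega^3$ with $\cO$. By the same two lemmas, we have
$\psi=u\wedge\Omega+d\eta^{3,0}$ on $X^\circ$, where $u$ is a closed one-form pulled
back from $N$. Hence $[u]\cup[\Omega]$ vanishes on $X^\circ$. Each $E_a$ is
null-homologous, because it lies over a circle and $H_2(X)=H_2(N)$. Thus
$H^4(X,\CC)\to H^4(X^\circ,\CC)$ is injective. Since $\int_{SU(2)}\Omega\neq0$, the
Leray--Hirsch theorem gives $[u]=0$. The Dolbeault class of $\psi$ therefore vanishes
on $X^\circ$, and so on $X'$ by Lemma~\ref{local}. On $(3,0)$-forms $\bar\partial=d$,
which completes the proof.
\end{proof}

\subsection{Smoothing the nodes}

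\begin{proposition}\label{conifold}
Let $C_1,\dots,C_r$ be distinct curves among the $C_P^\pm$. Suppose that
$\sum\lambda_l[C_l]=0$ in $H_2(X',\CC)$, with every $\lambda_l\neq0$. Then the manifold
$Z$ obtained from $X'$ by surgery on these two-spheres has a complex structure with
trivial canonical bundle. The remaining curves $C_P^\pm$ deform to disjoint curves in
$Z$ with the same normal bundles.
\end{proposition}

\begin{proof}
Contract the $C_l$ to ordinary double points, obtaining a compact complex space $X_0$.
At the $l$-th node, $\Omega$ is a unit times the residue form of $z_1z_2-z_3z_4=0$.
Extend it in the same way to the local smoothing $z_1z_2-z_3z_4=t_l$. Its period on the
three-sphere linking $C_l$ has a simple zero at $t_l=0$. Choose $t_l=t_l(s)$ so that this
period is $\lambda_ls$, where $s$ now denotes the deformation parameter. Then
$t_l'(0)\neq0$.

Away from the node, lift $\partial_s$ to a smooth $(1,0)$-vector field and expand in
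Lie derivatives. The local smoothing gives a closed formal three-form of the shape
\begin{align}\label{formal}
 \Omega(s)=f(s)\,e^{\iota_{\phi(s)}}\Omega,\qquad
 f(s)=1+\sum_{n\geq1}f_ns^n,\qquad\phi(s)=\sum_{n\geq1}\phi_ns^n.
\end{align}
Here $f_n$ is a smooth function and $\phi_n$ is a $(0,1)$-form with values in the
tangent bundle. We construct a closed form \eqref{formal} on the whole smooth locus of
$X_0$, each coefficient of which agrees with the local one near each node.

Suppose this has been done modulo $s^n$. Extend the local $f_n,\phi_n$ by cutoff
functions, and let $\Omega_n$ be the coefficient of $s^n$. The form $\psi=d\Omega_n$
vanishes near the nodes, so it extends to $X'$. Locally, $\Omega(s)$ is a product of three
one-forms, and the product of $d\Omega(s)$ with any two of them is zero. Taking the
leading term gives $\psi\in F^2A^4$. The period of $\Omega_n$ around $C_l$ is $\lambda_l$
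if $n=1$, and zero otherwise. By Stokes' theorem, $\psi$ is Poincar\'e dual to
$\pm\sum\lambda_l[C_l]$ or to zero. It is exact in either case, and
Proposition~\ref{strict} gives $\psi=d\eta$ with $\eta\in F^2A^3(X')$.

We can make $\eta$ vanish near the $C_l$. It is closed on a small disc bundle in
$\cO(-1)\oplus\cO(-1)$. On this disc bundle $H^1(\Omega^2)=H^1(T)=0$, since the graded
pieces of $T$ along the zero section are sums of line bundles of degree at least $-1$.
After subtracting $d$ of a $(2,0)$-form, $\eta$ is a holomorphic three-form there. The
homotopy formula for fiberwise scaling shows that this is $d$ of a holomorphic two-form.
So $\eta=d\vartheta$ near $C_l$, with $\vartheta$ of type $(2,0)$, and we subtract $d$ of a
cutoff of $\vartheta$. Changing $f_n$ and $\phi_n$ changes $\Omega_n$ by an arbitrary
element of $F^2A^3$. Replacing $\Omega_n$ by $\Omega_n-\eta$ completes the induction.

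Since $d\Omega(s)=0$, the form $\phi(s)$ is integrable. For every $n$, it defines a
deformation of the smooth locus over $\CC[s]/(s^n)$, which glues to the chosen local
smoothings. We obtain a formal deformation of $X_0$ with a section of its relative
dualizing sheaf. The space $X_0$ has a versal deformation \cite{Grauert}. By the direct
image theorem, the sections of the dualizing sheaves of its fibers are parametrized by a
complex space over the base, compatibly with base change. Our formal deformation gives
a formal arc in that space. By Artin approximation \cite{Artin}, there is a convergent
arc which agrees with it modulo $s^2$.

The nearby fibers along this arc are smooth, since $t_l'(0)\neq0$. They carry
nowhere-zero holomorphic three-forms, since $\Omega$ generates the dualizing sheaf of
$X_0$. Passing from the small resolution of a node to its smoothing replaces
$S^2\times D^4$ by $D^3\times S^3$ \cite{Clemens}. The remaining curves persist because
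their normal bundles have $H^1=0$.
\end{proof}

\section{Identification of the smooth manifold}\label{top}

\subsection{The bounding handlebody}
For a finite connected complex $L$ of dimension at most three, let $W(L)$ be a regular
neighborhood of $L$ in $\RR^7$. It is built from handles of index at most three. Hence
$\partial W(L)\to W(L)$ is three-connected, and $\partial W(L)$ has the $2$-type of $L$.
We use Wall's classification of stable thickenings \cite{Wall4} in the following form.
If $W$ is a compact oriented parallelizable seven-manifold built from handles of index
at most three, then every simple homotopy equivalence $W\to W(L)$ is homotopic to an
orientation-preserving diffeomorphism.

\begin{proposition}\label{real}
Let $K$ be a finite connected complex, and let $v_1,\dots,v_n\in\pi_2(K)$. There is a
finite three-complex $L$ with the $2$-type of $K$ which has the following property. For
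all large $m$, the manifold
\begin{align*}
 Z_m=\partial W(L)\,\#\,m(S^3\times S^3)
\end{align*}
has a complex structure with trivial canonical bundle, in which $v_1,\dots,v_n$ are
represented by disjoint rational curves with normal bundle $\cO(-1)\oplus\cO(-1)$.
\end{proposition}

\begin{proof}
Let $B_0\to K$ be given by Lemma~\ref{start}. By the relative Hurewicz theorem, the kernel
of $\pi_2(B_0)\to\pi_2(K)$ is a finitely generated $\ZZ\pi$-module. Let $L$ be obtained
from $B_0$ by attaching three-cells along generators $\kappa_1,\dots,\kappa_r$ of this
kernel. Then $L$ has the $2$-type of $K$.

Apply Proposition~\ref{gadget} successively to the $\kappa_l$ and to lifts of the $v_l$.
Let $B$ be the complex of the resulting system. Let $\mathcal Q$ consist of all its pants,
except for the distinguished pants $P_0$ belonging to the $v_l$. Attaching three-cells to
$B$ along the pants in $\mathcal Q$ gives a complex simple homotopy equivalent to $L$.

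Construct $X$ and $X'$ from this system. The manifold $X$ bounds a $D^4$-bundle $W_0$ over
$N$. Attach to $W_0$ the pieces $S^1\times D^2\times D^4$ of Lemma~\ref{round}, obtaining
$W'$ with boundary $X'$. Each piece is the union of a two-handle and a three-handle. In $N$,
the period $1$ of $E_a$ is null-homotopic and the period $\tau$ represents $a$. Since $N$ is
aspherical, the attaching map of the core $S^1\times D^2$ factors up to homotopy through
$\partial D^2$. Thus $W'$ is simple homotopy equivalent to the wedge of $B$ with one $S^3$
for each cuff.

The curve $C_P^\pm$ is the union of a three-holed sphere which induces $f_j\mapsto a_j$ and of
three normal discs to the Hopf surfaces. Hence both $C_P^+$ and $C_P^-$ represent $[P]$ in
$\pi_2(W')=\pi_2(B)$. Since $H_2(X')=H_2(W')$, we have
\begin{align}\label{relation}
 \sum_{P\in\mathcal Q}\bigl([C_P^+]-[C_P^-]\bigr)=0.
\end{align}
Apply Proposition~\ref{conifold} to these curves. The resulting threefold bounds the manifold
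$W$ obtained from $W'$ by attaching three-handles along them. The second curve of each pair
contributes a wedge summand $S^3$. Therefore $W$ is simple homotopy equivalent to
$L\vee\bigvee_mS^3$, where $m$ is the number of cuffs plus $|\mathcal Q|$. The classes $v_l$
are represented by curves which were not contracted.

The form $\Omega$ gives spin structures on $X$ and $X'$ which agree on $X^\circ$. The first
extends over $W_0$. Together they give a spin structure on the boundary of each attached
$S^1\times D^6$, and this extends over the interior. Spin structures also extend over
three-handles. So $W$ is spin, and hence parallelizable, as it has the homotopy type of a
three-complex. Wall's theorem identifies $\partial W$ with $Z_m$, compatibly with $\pi_2$.

It remains to obtain every large $m$. Adding one cuff and one pants by \eqref{gen} increases
$m$ by two. To change the parity, first apply Proposition~\ref{gadget} with $\kappa=0$. Add
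$P_1,\dots,P_d$ to $\mathcal Q$, and contract in addition the single curve $C_{P_0}^+$. Its
homology class is a combination of the classes $[C_P^+]$ with $P\in\mathcal Q$. Adding a large
multiple of \eqref{relation} gives a relation with no zero coefficient. This increases $m$ by
$2d+1$.
\end{proof}

\subsection{Flops and bordism}

\begin{proposition}\label{iii}
The conclusion of Theorem~\ref{main} holds under condition \textup{(iii)}.
\end{proposition}

\begin{proof}
Put $P=P(M)$. For $v\in\pi_2(M)$, let $\langle v\rangle\in\Omega_6^{\Spin}(P)$ be the class of
the map $\CC\PP^3\to P$ which sends a line to $v$. Complex conjugation shows that
$\langle-v\rangle=-\langle v\rangle$. So (iii) says that $[M]=\sum\langle v_l\rangle$.

The flop of a curve with normal bundle $\cO(-1)\oplus\cO(-1)$ preserves the triviality of the
canonical bundle. It also preserves the $2$-type, since the curve has real codimension four.
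Neighborhoods of the curves in the two small resolutions are the two halves of
\begin{align*}
 (S^3\times D^4\cup D^4\times S^3)/S^1\cong\CC\PP^3,
\end{align*}
where the circle acts with weights $(1,1,-1,-1)$. Thus flopping a curve of class $v$ changes the
bordism class by $\langle\epsilon v\rangle$, for a universal sign $\epsilon$.

Apply Proposition~\ref{real} to $K=M$ and the classes $\epsilon v_l$. Let $Z_m^+$ be obtained from
$Z_m$ by flopping these curves. As $Z_m$ bounds over $P$, we have $[Z_m^+]=[M]$. Kreck's theorem
\cite{Kreck} states that two closed spin six-manifolds, with maps to $P$ that are isomorphisms on
$\pi_1$ and $\pi_2$ and are spin bordant, become diffeomorphic after connected sum with copies of
$S^3\times S^3$. Hence, for a fixed large $m$ and some $a,b$,
\begin{align*}
 Z_m^+\#a(S^3\times S^3)\cong M\#b(S^3\times S^3).
\end{align*}
Homotopic embeddings of a union of two-spheres in a six-manifold are isotopic, and
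$\pi_2(SO(4))=0$. The smooth effect of the flops therefore depends only on the classes of the
curves. Thus $Z_{m+l}^+\cong Z_m^+\#l(S^3\times S^3)$ for all $l\geq0$. Taking $l\geq a$ proves the
proposition.
\end{proof}

\begin{lemma}\label{implies}
Each of conditions \textup{(i)} and \textup{(ii)} implies \textup{(iii)}.
\end{lemma}

\begin{proof}
Under (i), the regular neighborhood is a spin null-bordism over $P(M)$.

Under (ii), the space $P(M)$ fibers over a wedge of circles with fiber $K(A,2)$, where
$A=\pi_2(M)$. There is an exact sequence
\begin{align*}
 \Omega_6^{\Spin}(K(A,2))\longrightarrow\Omega_6^{\Spin}(P(M))\longrightarrow
 \bigoplus\Omega_5^{\Spin}(K(A,2)).
\end{align*}
The group $A$ is a direct limit of groups $\ZZ^n$. It is therefore enough to show that
$\Omega_5^{\Spin}(K(\ZZ^n,2))=0$, and that $\Omega_6^{\Spin}(K(\ZZ^n,2))$ is generated by the classes
$\langle v\rangle$.

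By surgery, every class in either group has a simply connected representative whose second
homology maps isomorphically to $\ZZ^n$. In dimension five, such a manifold is a connected sum of
copies of $S^2\times S^3$ \cite{Smale}, and it bounds. In dimension six, consider the index
polynomial $I(x)=x^3/6-p_1x/24$ on $H^2$. It is an odd, integer-valued polynomial, and it is a
bordism invariant. If $I=0$, the representative is a connected sum of copies of $S^2\times S^4$ and
$S^3\times S^3$ \cite{Wall5}, and it bounds. So $I$ determines the class.

Regard $v\in\ZZ^n$ as a linear form on $H^2$. The polynomial of $\langle v\rangle$ is
$J(v)=(v^3-v)/6$. The group generated by these polynomials contains
\begin{align*}
 J(2v)-8J(v)=v,\qquad J(v+w)-J(v)-J(w)=\tfrac12vw(v+w).
\end{align*}
Taking one more difference shows that it contains every product $uvw$. Modulo this group, an odd
integer-valued polynomial of degree at most three has the form
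$\frac12\sum_{j<l}\epsilon_{jl}v_j^2v_l$ plus a linear form, where the $v_j$ are a basis and
$\epsilon_{jl}\in\{0,1\}$. Evaluation on the dual basis shows that the linear form is integral.
Evaluation on sums of two dual basis vectors then gives $\epsilon_{jl}=0$.
\end{proof}

Theorem~\ref{main} follows from Proposition~\ref{iii} and Lemma~\ref{implies}. For
Corollary~\ref{calabi}, apply (i) to $\Sigma_g$, to $Y$, and to a wedge of $r$ circles. For the
first assertion of Corollary~\ref{types}, apply (i) to the three-skeleton. This also gives one
direction of the second assertion. Conversely, a closed manifold with $\pi_2=0$ can be made
aspherical by attaching cells of dimension at least four.

\end{document}
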